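# Computing Bi-Lipschitz Embeddings of Graphs into the Plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study minimum-distortion embeddings of unweighted graphs into the Euclidean plane. If an $n$-vertex graph embeds into $\mathbb R^2$ with distortion $c$, we compute in randomized polynomial time an embedding into $\mathbb R^2$ with distortion $2^{O(\sqrt{\log n\,\log 2c})}$. This is $n^{o(1)}$ whenever $c=n^{o(1)}$. The graph need not be planar. To our knowledge, no subpolynomial guarantee was known for arbitrary graphs, even for constant $c$. The algorithm tests for three obstructions, and we prove that their absence suffices for an embedding.

## 1 Introduction

A low-distortion embedding into a low-dimensional space supplies coordinates for data that is given only through distances. Often the data is an unweighted graph, such as the neighborhood graph of a sample. When the host is the line, such graphs are fairly well understood. Bădoiu et al. [3] turn the promise of distortion $c$ into an embedding of distortion $O(c^2)$, and Chubarian and Sidiropoulos [10] obtain distortion $\mathrm{poly}(c)$ in the presence of outliers.

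The plane is the natural host for visualization, and much less is known about it. The only positive results that [10] records in dimension two or more concern subsets of the sphere and ultrametrics. For general metrics and $d\ge3$, Matoušek and Sidiropoulos [16] proved that it is NP-hard to distinguish constant distortion in $\mathbb R^d$ from polynomial distortion. They left this question open for the plane. We show that for unweighted graphs the distinction can be made efficiently, and that the embedding can be found.

### 1.1 Our contribution

A *$c$-embedding* of a graph $G$ is a map $f:V(G)\to\mathbb R^2$ such that, after scaling, $d_G(p,q)\le\|f(p)-f(q)\|\le c\,d_G(p,q)$ for all $p,q$. The least such $c$ is the *distortion* of $f$.

**Theorem 1.** *There is a randomized algorithm with expected polynomial running time that takes a connected unweighted $n$-vertex graph $G$ and a number $c\ge1$, and does one of the following.*

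1. *It correctly reports that $G$ has no $c$-embedding into $\mathbb R^2$.*
2. *It outputs an embedding of $G$ into $\mathbb R^2$ with distortion $2^{O(\sqrt{\log n\,\log 2c})}$.*

*Which outcome occurs is decided in deterministic polynomial time.*

For every $\varepsilon>0$, the distortion is at most $(2c)^{O(1/\varepsilon)}n^{\varepsilon}$. We do not obtain a bound of the form $\mathrm{poly}(c,\log n)$, and we do not treat outliers. Both problems are left open.

### 1.2 Related work

**One-dimensional hosts.** Besides the line [1, 3], approximation algorithms are known for trees [4], outerplanar graphs [9], and subdivisions of a fixed graph [7]. Outlier embeddings are studied in [8, 10, 18]. Our plan of isolating a short list of obstructions follows [10].

**The plane.** Algorithms are known for subsets of the sphere [3] and for ultrametrics [2]. For general metrics, approximation within $n^{1/34-\varepsilon}$ is NP-hard, and there is no characterization of good embeddability by small subspaces [16].

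**Metric surfaces.** Bonk and Kleiner [6] showed that Ahlfors 2-regular, linearly locally connected spheres have quasisymmetric parametrizations. Our Lemmas 5 and 6 use discrete versions of their hypotheses. Their conclusion does not suffice here, because a quasisymmetric map can distort distances polynomially. Bi-Lipschitz parametrizations need not exist [15].

**Borrowed tools.** We use fat minors [9, 13], SPQR trees [11], Whitney decompositions, and the left-to-right order of a planar $st$-graph [19]. The alternation of ridges and valleys in Section 7 is inspired by Nash's corrugations [17]. The Laplace noise in Section 8 is used as in differential privacy [12].

### 1.3 High-level overview of the algorithm

**Obstruction 1: Density.** A ball of radius $R$ can contain only $O(c^2R^2/r^2)$ points that are pairwise more than $r$ apart.

**Obstruction 2: Crossings.** We find a minor $H$ of $G$ that approximates its metric and whose pieces are far from one another. A $c$-embedding draws these pieces disjointly, so $H$ must be planar.

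**Obstruction 3: Enclosures.** A short cycle cannot enclose a distant vertex. Whether this happens depends on the plane embedding of $H$. We find a suitable one by solving linear equations over $\mathbb F_2$.

**Constructing the coordinates.** If no obstruction appears, we fill the faces of $H$ to obtain a triangulated sphere. The first coordinate is a Lipschitz function that increases and decreases at a definite rate from every point. We build it from coarse scales to fine ones, maintaining a spanning tree of ridges and a dual tree of valleys. Refining the scale by a large factor $b$ costs a factor $\mathrm{poly}(c)$ that is *independent of $b$*, and we pay $\mathrm{poly}(b)$ only once. Balancing these costs gives the bound of Theorem 1.

We then perturb the first coordinate randomly, so that nearby level sets have nearly equal lengths. The second coordinate is a corrected arc length along the level sets.

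Any algorithm that rejects only on these three tests must have a guarantee that depends on $n$. Laakso graphs pass them with constant parameters, yet require distortion $\Omega(\sqrt{\log n})$ [14].

### 1.4 Organization

Section 2 fixes notation. Section 3 states six lemmas and derives Theorem 1 from them. Sections 4–8 prove the lemmas.

## 2 Preliminaries

### 2.1 Graphs and constants

Graphs are finite and connected, with unit edge lengths. Closed balls are written $B_G(p,r)$. The *intrinsic diameter* of a subgraph is measured along its own edges. A set is *$r$-separated* if its pairwise distances exceed $r$, and an *$r$-net* is a maximal such set.

Put $\kappa=2c$. We write $a\lesssim b$, or $a=O^*(b)$, if $a\le\kappa^{O(1)}b$ with an absolute exponent. We write $a\approx b$ if $a\lesssim b\lesssim a$.

**Definition 1 (Growth).** Let $N(R,r)$ be the largest size of an $r$-separated subset of a ball of radius $R$. Suppose that one of the following bounds holds for all $R\ge r\ge1/2$.

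- If $N(R,r)\lesssim(R/r)^2$, the graph has *quadratic growth*.
- If $N(R,r)\lesssim(R/r)^2\log(2R/r)$, it has *almost quadratic growth*.
- If $N(R,r)\lesssim(R/r)^3$, it is *doubling*.

**Definition 2 (Co-connected).** A graph is *co-connected* if, for all $p$ and $r\ge1$, the vertices at distance more than $O^*(r)$ from $p$ lie in one component of the complement of $B(p,r)$.

**Definition 3 (Fat model).** An *$s$-fat model* of $P$ in $G$ consists of connected subgraphs $Q_v$ for $v\in V(P)$ and $\beta_e$ for $e\in E(P)$, called *pieces*. The piece $\beta_e$ meets $Q_v$ when $v$ is an end of $e$. All other pairs of pieces are more than $s$ apart.

### 2.2 Plane graphs

**Definition 4 (Shallow).** A plane embedding is *$\alpha$-shallow* if every vertex strictly inside a cycle $C$ is within distance $\alpha|C|$ of $C$. It is *shallow* if this holds with $\alpha\lesssim1$.

An element of the mod 2 cycle space *separates* two faces if a dual path between them crosses it an odd number of times. If a sum separates two faces, then so does one of its terms.

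Every cycle in $B(z,r)$ is a sum of fundamental cycles of a BFS tree rooted at $z$. These lie in $B(z,r)$ and have length at most $2r+1$. Hence, in a shallow plane graph, all vertices farther than $O^*(r)$ from $z$ lie in the outer face of the subgraph induced by $B(z,r)$.

**Definition 5 (Height function).** Let $T$ be a triangulated disc and let $x_0:V(T)\to\mathbb R$. An edge is *steep* if $x_0$ changes by at least 2 along it, and steep edges are directed upward. We call $x_0$ a *$\Lambda$-height function* if:

- it changes by at most $\Lambda$ along every edge;
- the steep edges form a digraph on $V(T)$ with a single source $\mathbf s$ and a single sink $\mathbf t$;
- the boundary of $T$ consists of two directed $\mathbf s$–$\mathbf t$ paths.

## 3 The Main Algorithm

### 3.1 Technical ingredients

All computations in the following lemmas take polynomial time.

**Lemma 1 (Fat models).** *Given a doubling graph $G$ and an integer $s\ge1$, we can compute a simple connected graph $P$ and an $s$-fat model of $P$ in $G$ whose pieces have intrinsic diameter $\lesssim s$. If $\pi(p)$ is a vertex $v$ with $Q_v$ nearest to $p$, then*
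$$d_P(\pi p,\pi q)+1\approx d_G(p,q)/s+1.\tag{1}$$
*The graph $P$ inherits from $G$ each growth condition, as well as co-connectedness.*

**Lemma 2 (Planarity).** *If $G$ has a $c$-embedding into $\mathbb R^2$ and $s=\lceil c\rceil$, then the graph of Lemma 1 has a shallow plane embedding.*

**Lemma 3 (Choosing the embedding).** *Given $\alpha\lesssim1$ and a graph $H$ of degree $\lesssim1$, we can either compute a shallow plane embedding of $H$ or correctly decide that $H$ has no $\alpha$-shallow one.*

**Lemma 4 (Filling).** *Let $H$ be a shallow simple plane graph of quadratic growth with at least one edge. We can compute a loopless triangulation $S\supseteq H$ of the sphere, of degree $\lesssim1$, such that:*

1. *$d_S\approx d_H$ on $V(H)$, and $\operatorname{diam}S\approx\operatorname{diam}H$;*
2. *$S$ has almost quadratic growth and is co-connected;*
3. *some point of $S$ is at distance $\gtrsim\operatorname{diam}S$ from $H$.*

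**Lemma 5 (First coordinate).** *Let $S\supseteq H$ be as in Lemma 4. Let $b\ge\kappa^{C}$ be an integer, where $C$ is a large absolute constant, and suppose $\operatorname{diam}S\ge b^2$. We can compute a disc $T\supseteq H$ in the barycentric subdivision of $S$, and a $\Lambda$-height function on $T$ with $\Lambda\le b^7\kappa^{O(\log_b\operatorname{diam}S)}$.*

**Lemma 6 (Second coordinate).** *Let $T$ be a triangulated disc with a $\Lambda$-height function. Suppose $T$ is a subgraph of an $N$-vertex graph of almost quadratic growth. With high probability we can compute $\phi:V(T)\to\mathbb R^2$ such that*
$$d_T(p,q)/D-1\le\|\phi(p)-\phi(q)\|\le D\,d_T(p,q),\qquad D=(\kappa\Lambda\log N)^{O(1)}.$$

### 3.2 The algorithm

Let $b=\lceil2^{C\sqrt{\log n\log\kappa}}\rceil$. If $n\le b^6$, place the vertices at the points $1,\dots,n$ of a line, which has distortion at most $n^2$. Otherwise $b\ge\kappa^C$, and we proceed as follows.

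**Step 1: Density.** For each power of two $r\ge1/4$, up to $n$, compute an $r$-net. Reject if some ball of radius $R\ge r$ contains more than $(3cR/r)^2$ of its points.

**Step 2: Crossings and enclosures.** Apply Lemma 1 with $s=\lceil c\rceil$ to obtain a graph $H$ and a map $\pi$. Apply Lemma 3 with the constant of Lemma 2, and reject if it returns no embedding.

**Step 3: Coordinates.** Apply Lemmas 4, 5 and 6 to obtain $S$, $T$ and $\phi$.

**Step 4: Rounding.** Let $M$ be the largest number of vertices of $G$ that $\phi\circ\pi$ sends into one half-open unit square of the integer grid. Move the vertices in each square to distinct points of $\frac1M\mathbb Z^2$ in that square.

### 3.3 Analysis

*Proof of Theorem 1.* A $c$-embeddable graph passes Step 1 by an area argument, and passes Step 2 by Lemma 2. So rejections are correct.

Suppose that $G$ passes both steps. An $r$-separated set injects into any $r'$-net with $r'\le r/2$, by moving each point to a nearest net point. Hence $G$ and $H$ have quadratic growth. In particular $b^3<\sqrt n\lesssim\operatorname{diam}S\lesssim n$, so Lemma 5 applies. It gives
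$$\log\Lambda=O\Big(\log b+\frac{\log n\,\log\kappa}{\log b}\Big)=O\big(\sqrt{\log n\log\kappa}\big).$$

The barycentric subdivision of $S$ has almost quadratic growth and $n^{O(1)}$ vertices. On $V(H)$ we have $d_H\lesssim d_S\lesssim d_T\le2d_H$. By (1) and Lemma 6, the map $\phi\circ\pi$ sends a pair at distance $d$ to a pair at distance between $d/D'-2$ and $D'd$, where $D'=2^{O(\sqrt{\log n\log\kappa})}$.

Vertices sent into a common unit square are therefore within distance $4D'$, so $M\lesssim D'^2$. Step 4 changes each distance by at most 3 and makes it at least $1/M$. The final distortion is $D'^{O(1)}$. We check this bound, and repeat Lemma 6 and Step 4 if it fails. ∎

## 4 Fat Models and Planarity

*Proof of Lemma 1.* Put $\sigma=100s$ and $r=\kappa^{C'}s$. We fix the constant $C'$ below, and until then the implicit constants do not depend on it.

**A sparse skeleton.** Take an $r$-net. If it has one point, let $P$ be a single vertex. Otherwise join every two net points at distance at most $3r$ by a directed shortest path, called a *track*. Color the tracks with $O^*(1)$ integers so that tracks of equal color are more than $r$ apart.

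A *position* is a track together with one of its vertices. Its *route* runs forward along the track until the first vertex within distance $\sigma$ of a track of smaller color. It then jumps to such a track along a shortest path, and repeats. The route has $O^*(1)$ runs and length $O^*(r)$. It ends at a net point, called its *destination*.

Two positions are *adjacent* if their vertices are equal or adjacent. For each pair of distinct net points that are the destinations of adjacent positions, choose one such pair of positions. Let $\Gamma$ consist of all destinations, the chosen routes, and the edges joining the chosen pairs.

The positions on one track have $O^*(1)$ destinations, and these are connected in $\Gamma$ by paths of length $O^*(r)$. Any two positions at distance $d$ are connected through $O(d/r+1)$ tracks. Hence any two destinations $z,z'$ satisfy
$$d_\Gamma(z,z')\lesssim d_G(z,z')+r.\tag{2}$$

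Call the destinations and the ends of the runs in $\Gamma$ *events*. A ball of radius $r$ contains at most $M\lesssim1$ events. Every jump is within distance $\sigma$ of an event. If vertices of runs on two different tracks are within distance $\sigma$, then the one on the track of larger color ends its run, so it is an event.

**Zones.** Start with the balls of radius $\sigma$ around the events. While two of the current sets are within distance $\sigma$, unite them together with a shortest path between them. Call the final sets *zones*.

A set formed from $j$ balls has intrinsic diameter at most $3\sigma j$. Fix $C'$ so that $r\ge6\sigma M$. The first set formed from more than $M$ balls would have diameter at most $r$, which is impossible. So the zones have intrinsic diameter at most $r$, and they are more than $100s$ apart.

**The model.** Let $\hat E$ be the $10s$-neighborhood of a zone $E$. A *link* is a path in $\Gamma$ that joins two different sets $\hat E$ and has no inner vertex in any of them. Links avoid the zones. So each link is a subpath of one track, of length more than $80s$, and links on different tracks are more than $100s$ apart. Distinct links on the same track are edge-disjoint.

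The vertices of $P$ are the zones. For each pair of zones joined by a link, choose one link and create an edge $e$. Let $\beta_e$ be this link without its first and last $20s$ edges. Let $Q_E$ consist of $E$ and, for each end $a\in\hat E$ of a chosen link, the $20s$ removed edges at $a$ and a shortest path from $a$ to $E$.

We check that the model is fat.

- Each $Q_E$ is within $30s$ of $E$, so distinct sets $Q_E$ are more than $40s$ apart.
- Distinct paths $\beta_e$ are at least $40s$ apart, since tracks are shortest paths.
- Suppose $E$ is not an end of $e$. Then $\beta_e$ is more than $10s$ from $E$. The rest of $Q_E$ is within $20s$ of link ends $a\in\hat E$. Each such $a$ is more than $80s$ from the link of $e$, since it lies on another track, or on the same track beyond an end of that link.

Every vertex is within $O^*(r)$ of a destination. Every zone is within $\Gamma$-distance $O^*(r)$ of one. A path of length $\ell$ in $\Gamma$ between zones yields a walk in $P$ of length at most $\ell/(80s)$. Together with (2) and $r\lesssim s$, this gives (1).

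The growth conditions pass to $P$ by (1), because the sets $Q_v$ are pairwise more than $s$ apart. Co-connectedness passes to $P$ by projecting paths with $\pi$. ∎

*Proof of Lemma 2.* Let $f$ be a $c$-embedding, and draw the edges of $G$ as segments. If two segments meet, they have endpoints within Euclidean distance $c$, and hence within graph distance $c$. So pieces that are more than $s$ apart have disjoint drawings.

In the drawing of each $\beta_{uv}$, choose an arc that joins the drawings of $Q_u$ and $Q_v$ and otherwise avoids them. In the drawing of each $Q_v$, choose a tree connecting the ends of its arcs. Contracting these trees gives a plane embedding of $P$.

A cycle $C$ of $P$ comes from a closed curve of Euclidean diameter $O^*(|C|)$. If $v$ is strictly inside $C$, then $f(Q_v)$ is inside this curve. Since $f$ is non-contracting, (1) gives $d_P(v,C)\lesssim|C|$. ∎

## 5 Choosing the Plane Embedding

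*Proof of Lemma 3.* Suppose that an $\alpha$-shallow embedding exists. Try every choice of a vertex $o$ on its outer face, and root the block tree at $o$. For a block $B$, let $o_B$ be its vertex closest to $o$. For $v\in B-o_B$, let $h(v)$ be the largest distance from $v$ to a vertex all of whose paths to $o$ contain $v$.

Call an embedding of $B$ *$\beta$-good* if $o_B$ is on the outer face and
$$h(v)+d(v,C)\le\beta|C|\quad\text{whenever $v$ is strictly inside a cycle $C$ of $B$.}$$
The $\alpha$-shallow embedding is $\alpha$-good on every block.

**Assembling the blocks.** Suppose we have a $\beta$-good embedding of each block. Place the blocks at $o$ side by side. At each cut vertex $v\in B-o_B$, place the child blocks side by side in one angle of $B$ at $v$. Choose the angle whose shortest enclosing cycle in $B$ is longest, where an angle in the outer face counts as infinite.

A vertex strictly inside a cycle $C$ of $B$ equals, or hangs from, some $v\in B-o_B$. If $v$ is strictly inside $C$, goodness bounds its distance to $C$.

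Otherwise $v\in C$, and $C$ encloses the chosen angle. Then every angle at $v$ is enclosed by a cycle of length at most $|C|$. The vertex $v$ is not on the outer face of the union of these $O^*(1)$ cycles. So $v$ is strictly inside a cycle of length $O^*(|C|)$, and $h(v)\lesssim\beta|C|$. Thus the assembled embedding is $O^*(\beta)$-shallow.

It remains to embed one block $B$ that contains a cycle. Try every edge $e_0$ at $o_B$ as an edge with the outer face on its left, and root the SPQR tree at $e_0$. The embeddings then correspond to independent choices of a reflection for each R-node and of a linear order of the children of each P-node [11].

**Sorting the P-nodes.** Let $X_1,\dots,X_k$ be the subgraphs represented by the children of a P-node with poles $s,t$. Let $\ell_i$ be the $s$–$t$ distance in $X_i$. Let $D_i$ be the maximum of $h(v)+d(v,s)$ over the non-pole vertices of $X_i$, or $0$ if there are none. Put $\beta=2(\alpha+1)$. Number the children so that $\ell_1$ is smallest and $D_i+\beta\ell_i$ is nondecreasing for $i\ge2$.

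Take an $\alpha$-good embedding. If $X_j$ lies between $X_i$ and $X_1$, then its non-pole vertices are inside a cycle through $s$ of length at most $2\ell_i$. Hence $D_j\le\beta\ell_i$.

On each side of $X_1$, sort the children so that their indices increase outward. Do this by adjacent swaps, exchanging each inverted pair once. For an inverted pair with $i<j$, we have $D_j\le\beta\ell_i$ and $D_i+\beta\ell_i\le D_j+\beta\ell_j$. Therefore $D_i\le\beta\ell_j$ as well.

Deleting either of the two swapped children gives the same plane graph before and after the swap. So a swap can bring $v$ inside a cycle $C$ only if $v$ is a non-pole vertex of one child and $C$ traverses the other from pole to pole. In that case $h(v)+d(v,C)\le\beta|C|$, by the two inequalities above.

After sorting all P-nodes, the embedding is therefore $\beta$-good. A sorted embedding is described by one bit for each R-node and one bit for each child $X_i$ with $i\ge2$, giving its side.

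**Linear equations.** The cyclic order of three edges at a vertex depends on at most one bit, which belongs to the node where the three edges become separated. The side of an oriented cycle $C$ containing $v$ is determined by one such cyclic order, at the point where a fixed path from $v$ first meets $C$. The same holds for the side containing $e_0$, and the outer side is known if $e_0\in C$. So "$v$ is outside $C$" is an affine equation over $\mathbb F_2$.

For all distinct $v,z\in B$ with $v\ne o_B$, take a BFS tree of $B-v$ rooted at $z$. Impose this equation for each of its fundamental cycles $C$ with $h(v)+d(v,C)>\beta|C|$. For the correct $o$ and $e_0$, the sorted embedding solves the system.

Conversely, suppose that a solution places $v$ strictly inside a cycle $C'$. Choose $z\in C'$. Then $v$ is inside a fundamental cycle of length at most $|C'|+1$ that lies within distance $|C'|/2$ of $z$. So every solution is $3\beta$-good.

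We report failure if $H$ is nonplanar, or if no choice of $o$ makes all blocks solvable. ∎

## 6 Filling the Faces

*Proof of Lemma 4.* View $H$ as embedded in the sphere. Diameters of walks are measured in $d_H$.

**Arcs.** Consider a face with boundary walk $W$. Its *arcs of level $0$* are the edges of $W$. To form level $j+1$, go around $W$ from a fixed starting point and group consecutive arcs of level $j$. Close a group as soon as its diameter reaches $2^{j+1}$; the last group may be smaller. Stop at the first level $J$ with $2^J>\operatorname{diam}W$, where $W$ is the only arc.

An arc of level $j$ has diameter at most $2^{j+1}$. Either it has diameter at least $2^{j-1}$, or a neighboring arc of the same level does.

We claim that a ball of radius $r=2^j$ meets $O^*(1)$ arcs of level $j$, over all faces. For $r\le20$ this follows from the degree bound. Otherwise it suffices to count arcs of diameter at least $r/2$ that meet the concentric ball of radius $3r$.

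Partition $H$ into the connected Voronoi regions of an $(r/20)$-net. Each such arc meets three regions, and only $O^*(1)$ triples of regions are available. No triple is met by three arcs. Indeed, for each of these arcs we could add a vertex inside its face and join it to the three regions. These additions do not cross, and they would give a $K_{3,3}$ minor in a planar graph. This proves the claim.

Consequently, each arc consists of $O^*(1)$ arcs of the previous level. Also, a ball of radius $R\ge2^j$ meets $O^*((R/2^j)^2)$ arcs of level $j$.

**Tiles.** Let ring $0$ be $W$. Inside the face, draw concentric rings $1,\dots,J$, where ring $j$ has a segment of $2^j$ edges for each arc of level $j$. For each end of an arc of level $j\ge1$, join its copies on rings $j-1$ and $j$ by a *spoke* of length $2^{j-1}$.

This divides the face into *tiles*. There is one tile of level $j$ for each arc of level $j\ge1$. There is also one tile inside ring $J$, to which we assign level $J$ and the arc $W$.

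A tile of level $j$ is a polygon with $O^*(1)$ sides of length $2^{j-1}$. Cone it from a new center, and subdivide each resulting triangle regularly into unit triangles. This defines $S$.

A path across a tile can be replaced by a path along its boundary that is at most $O^*(1)$ times as long. To see this, project it radially, or go around the tile if it comes halfway to the center. Thus paths can be pushed onto $H$, the rings and the spokes. We can then collapse the spokes and replace each ring segment by a shortest path of $H$ between the ends of its arc. It follows that $d_H\lesssim d_S$ on $V(H)$, and that:

> (∗) If $p\in H$, $r\ge1$, and a tile of level $j$ meets $B_S(p,r)$, then $2^j\lesssim r$ and its arc lies in $B_H(p,O^*(r))$.

Every point of a tile of level $j$ is within $O(2^j)$ of its arc. This completes the proof of (1).

By shallowness, the boundary of the outer face has diameter $\gtrsim\operatorname{diam}H$. The center of its innermost tile therefore proves (3).

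For (2), consider a ball of radius $R$ centered in a tile of level $j$. If $R\le2^j/1000$, the ball lies well inside a flat cone made of $O^*(1)$ equilateral sectors, where both properties are immediate. Otherwise it lies in a ball of radius $O(R)$ centered on $H$. So we need only consider balls centered at $p\in H$.

**Growth.** Take an $r$-separated subset of $B_S(p,R)$. Its points within $r/4$ of $H$ number $O^*((R/r)^2)$, by the growth of $H$.

The other points lie in tiles with $r\lesssim2^j\lesssim R$. At level $j$ there are $O^*((R/2^j)^2)$ such tiles, by (∗). Each contains $O^*((2^j/r)^2)$ of the points. Summing over the levels gives almost quadratic growth.

**Co-connectedness.** Given $r$, choose $R=O^*(r)$ to exceed both bounds in (∗). Let $X$ be the subgraph of $H$ induced by $B_H(p,R)$. Let $Y$ be the union of:

- $X$;
- all faces of $H$ whose boundary lies in $X$;
- all tiles whose arc lies in $X$ and whose level satisfies $2^j\le R$.

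Then $Y$ contains every tile meeting $B_S(p,r)$, and $Y\subseteq B_S(p,O^*(r))$. In each remaining face, the selected tiles form discs, each attached along a proper part of the boundary walk.

A vertex of $S$ that is sufficiently far from $p$ lies in a face of $H$ with a boundary vertex far from $p$. By shallowness, it lies in the outer face of $X$. So any two such vertices are joined by a curve avoiding $X$. This curve can be rerouted around the discs so that it avoids $Y$. The triangles it meets contain a path avoiding $B_S(p,r)$. ∎

## 7 The First Coordinate

Throughout this section, implicit constants are independent of $b$ and of the scale. The constant $C$ in $b\ge\kappa^C$ is large compared with their exponents.

### 7.1 Nested skeletons

Choose $m$ with $b^{m+1}\le\operatorname{diam}S<b^{m+2}$. Let $P_0=S$, and let $\pi_0$ be the identity.

For $1\le k\le m$, apply Lemma 1 to $S$ with $s=b^k$. The resulting graph is co-connected, so deleting any vertex leaves a component containing all but $O^*(1)$ vertices. Following these large components through the block tree, we reach a block from each of whose vertices only $O^*(1)$ vertices hang. Call this block $P_k$.

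The graph $P_k$ has diameter $\gtrsim b$, so it is 2-connected. It is doubling and co-connected. The map $\pi_k$ to the nearest retained piece satisfies (1). Each $P_k$ is built directly from $S$, so the constants do not accumulate.

Fix $k\ge1$ and write $P=P_k$ and $P'=P_{k-1}$. Distances below are measured in $P'$. Map the pieces of the model of $P$ into $P'$ by $\pi_{k-1}$, joining the images of adjacent vertices by shortest paths. This gives a $100\theta$-fat model of $P$ in $P'$, where $\theta\approx b$ is a multiple of 100. Its pieces have intrinsic diameter $O^*(b)$.

We normalize this model. For each edge $uv$, follow a path in $\beta_{uv}$ from $Q_u$ toward $Q_v$, and stop at the first vertex at distance $\theta$ from $Q_v$. Add this initial path to $Q_u$. Join its end to $Q_v$ by a shortest path, called the *bridge* of $uv$. Finally, replace each enlarged $Q_v$ by a BFS spanning tree of it. Then:

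- the trees have intrinsic diameter $O^*(b)$ and are at least $\theta$ apart;
- each bridge is a shortest path of length $\theta$ between its two trees;
- each bridge is at least $\theta$ away from all other trees and bridges.

Let $\Gamma$ be the union of the trees and bridges. By (1), every vertex of $P'$ is within $O^*(b)$ of $\Gamma$. Moreover, $d_\Gamma\lesssim d_{P'}+b$ on $\Gamma$, and $d_P(u,v)\lesssim1+d_{P'}(Q_u,Q_v)/b$.

By induction on $k$, the graph $P'$ is embedded in the sphere. Contracting the trees embeds $P$. We call the faces of $\Gamma$ *cells*. They correspond to the faces of $P$.

**Lemma 7.** *Every cell has diameter $O^*(b)$, and so contains at most $b^4$ vertices and faces of $P'$. Every face of $P$ has $O^*(1)$ vertices.*

*Proof.* From the induction on $k$ we use only that the faces of $P'$ have at most $b$ vertices. Let $\rho=O^*(b)$ be sufficiently large. Suppose that two faces $f_1,f_2$ of $P'$ lie in one cell and are more than $3\rho$ apart.

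Let $Z$ be the mod 2 boundary of the union of the faces within distance $\rho$ of $f_1$. It separates $f_1$ from $f_2$ and is at distance at least $\rho$ from both.

Project each vertex of $Z$ to a nearest vertex of $\Gamma$, and each edge to a path of length $O^*(b)$ in $\Gamma$. This writes $Z$ as a sum of cycles of $\Gamma$ and closed walks of length $O^*(b)$ that meet $Z$. The cycles of $\Gamma$ do not separate two faces in one cell. The short walks do not separate $f_1$ from $f_2$, by co-connectedness. This is a contradiction.

The counting statements follow from doubling and the separation of the trees. ∎

Call the middle three fifths of a bridge its *sill*, and fix an edge at its center, called its *gate*.

**Lemma 8.** *Let $e,e'$ be distinct edges on a face of $P$. Their sills are joined by a path $\gamma$ of length $O^*(b)$ that has no inner vertex in $\Gamma$. This path stays at distance at least $\theta/10$ from the part of $\Gamma$ outside the two sills.*

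*Proof.* The face is bounded by a cycle. Take the trees and bridges of this cycle and delete the interiors of the two sills. Two parts $\Gamma_1,\Gamma_2$ remain, at distance at least $3\theta/5$.

Mark each edge of $P'$ that has exactly one end within distance $\theta/4$ of $\Gamma_1$. The boundary of the cell has exactly two marked edges, one on each sill. Every face of $P'$ has an even number of marked edges. So the two marked boundary edges are connected by a chain of faces in the cell, each containing a marked edge.

These faces have $O^*(1)$ vertices, all at distance at least $\theta/5$ from $\Gamma_1\cup\Gamma_2$. The same bound holds for the distance to the other trees and bridges. Indeed, a path to them must meet the boundary of the cell, and the two sills are far from them.

Among the vertices of these faces, choose a shortest sequence from one sill to the other with steps of length at most $\theta/10$. Its alternate terms are $(\theta/10)$-separated. By doubling and Lemma 7, it has $O^*(1)$ terms. Join consecutive terms by shortest paths, and take a minimal subpath between the two sills. ∎

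### 7.2 Drainages

**Definition 6.** A *$\lambda$-drainage* of a 2-connected graph $P$ embedded in the sphere consists of a rooted spanning tree $A$, an edge $e_0\notin A$, and a function $x$ on the vertices and faces.

The fundamental cycle of $e_0$ is called the *rim*, and it must contain the root. The edges outside $A$ form a spanning tree of the dual, which we direct toward $e_0$. Thus every face has one *outgoing edge*, and this edge is $e_0$ for the two faces at $e_0$. We require:

1. $|x(v)-x(F)|\le\lambda$ whenever $v$ lies on $F$;
2. $x$ increases by at least 1 from each non-root vertex to its parent;
3. $x$ decreases by at least 1 from each face across its outgoing edge, unless that edge is $e_0$.

**Lemma 9.** *From a $\lambda$-drainage of $P=P_k$ with $\lambda\ge b^4$, we can compute an $O^*(\lambda)$-drainage of $P'=P_{k-1}$. Its rim lies in the trees and bridges of the old rim.*

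*Proof.* Delete from $\Gamma$ the gates of all edges outside $A$. This leaves a tree $A_0$. Let $e_0'$ be the gate of $e_0$. Root $A_0$ at a vertex of the fundamental cycle of $e_0'$ that belongs to the tree of the old root. A *passage* is a walk in the dual of $P'$ that crosses no edge of $A_0$.

Let $e\ne e_0$ be an edge outside $A$, and let $e^+$ be the outgoing edge of the face into which $e$ leads. Apply Lemma 8 to $e$ and $e^+$. Follow the sill of $e$, then $\gamma$, then the sill of $e^+$. This gives a passage between their gates, all of whose faces touch $\gamma$ or one of the two sills.

Choose $\mu\lesssim1$ so that each such passage has fewer than $\mu b$ steps, and so that $\theta$ plus the intrinsic diameter of any tree is at most $\mu b$.

**Heights on $\Gamma$.** Put $U(v)=\mu b\,x(v)$. For $e\notin A$, put $W(e)=\mu b\,(x(F_e)-\lambda)$, where $F_e$ is the face whose outgoing edge is $e$. For $e_0$, use the lower of its two faces. Then
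$$W(e^+)\le W(e)-\mu b,\qquad 0\le U(v)-W(e)\le2\mu b\lambda\quad\text{for each end $v$ of $e$.}$$

Define $h$ on $\Gamma$ to equal $U(v)$ on $Q_v$ and $W(e)$ on the sill of each $e\notin A$. Extend it linearly over the remaining parts of the bridges. We need three properties of $h$.

First, $h$ is $O^*(\lambda)$-Lipschitz for $d_{P'}$. For pairs at distance at least $\theta$, this follows from $d_P\lesssim1+d_{P'}/b$. Closer pairs lie in one bridge and its two trees, where $h$ is an $O^*(\lambda)$-Lipschitz function of the distance to one tree.

Second, moving $i$ steps toward the root of $A_0$ increases $h$ by at least $i-3\mu b$.

Third, on the boundary of a cell, between consecutive deleted gates, $h$ first weakly increases and then weakly decreases. This holds because that part of the boundary follows a path of $A$.

Extend $h$ to $P'$ by
$$g(p)=\max_{a\in\Gamma}\big(h(a)-K\,d_{P'}(p,a)\big),$$
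where $K=O^*(\lambda)$ is sufficiently large. Then $g=h$ on $\Gamma$, and $g$ is $K$-Lipschitz.

Moreover, $g\le W(e)$ on the path $\gamma$ from $e$ to $e^+$. To see this, let $p\in\gamma$. A vertex $a$ on either sill has $h(a)\le W(e)$. Any other $a\in\Gamma$ has $d(p,a)\ge\theta/10\gtrsim|\gamma|$, so
$$h(a)\le W(e)+O^*(\lambda)\big(|\gamma|+d(p,a)\big)\le W(e)+K\,d(p,a).$$

**The dual tree.** For a face $f$ of $P'$, let $g(f)$ be the minimum of $g$ on its vertices. Define
$$w(f)=\min_{f=f_0,\dots,f_t}\ \max_i\,\big(g(f_i)+i\big),$$
where the minimum is over passages ending at a face incident with $e_0'$. This is a shortest-path computation.

Every face not incident with $e_0'$ has a next face on an optimal passage, where $w$ is smaller by at least 1. Choose the crossed edge as its outgoing edge. Together with $e_0'$, these edges form a spanning tree of the dual. The remaining edges form a spanning tree $A'\supseteq A_0$ of $P'$, with the required rim.

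*Claim 1. If $f$ contains $a\in\Gamma$, then $|w(f)-h(a)|\lesssim\lambda$.*

The lower bound follows from $w(f)\ge g(f)$. For the upper bound, follow the boundary of the cell of $f$ from $a$, in a direction in which $h$ does not increase. We reach the deleted gate of some edge $e$. This gives a passage of at most $b^4$ steps on which $g\le h(a)$.

Continue with the passages from $e$ to $e^+$, from $e^+$ to $e^{++}$, and so on. The $j$-th of them, counting from $0$, has at most $\mu b$ steps and satisfies $g\le W(e)-j\mu b$. Hence $w(f)\le h(a)+b^4+\mu b$.

*Claim 2. Faces with a common vertex have values of $w$ within $O^*(\lambda)$.*

If the vertex is in $\Gamma$, use Claim 1. Otherwise, going around the vertex gives a passage of $O^*(1)$ steps between the faces. We can prepend it to an optimal passage.

For each vertex $p$, choose an incident face $f_p$ and put $\bar w(p)=w(f_p)$.

*Claim 3. If $p_i$ is the $i$-th ancestor of $p$ in $A'$, then $\bar w(p_i)\ge\bar w(p)+i-O^*(\lambda)$.*

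Within $A_0$, this follows from Claim 1 and the second property of $h$. The path from $p$ reaches $A_0$ within one cell, and so within $b^4\le\lambda$ steps. It therefore suffices to prove $\bar w(p)\le\bar w(q)+O^*(\lambda)$ for each $q\neq p$ on this initial part, including its last vertex.

Let $e$ be the edge by which the path enters $q$. Let $X$ be the subtree below $e$. It contains $p$ and no vertex of $\Gamma$.

The edges leaving $X$ are $e$ and the edges of the dual tree path between the two faces at $e$. Each face on that dual path is reached from one of its two ends by following outgoing edges. By Claim 2, every edge leaving $X$ therefore lies on a face with $w\le\bar w(q)+O^*(\lambda)$.

Now follow a shortest path from $p$ to a vertex of $\Gamma$ attaining the maximum in $g(p)$. The function $g$ increases along this path. Let $z$ be its last vertex before it first leaves $X$. Let $f$ be a face on the leaving edge with $w(f)\le\bar w(q)+O^*(\lambda)$.

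The faces along the path from $p$ to $z$ contain a passage from $f_p$ to $f$. It has at most $b^4$ steps, and $g\le g(z)$ on it. Therefore
$$\bar w(p)\le\max\{g(z),w(f)\}+b^4\le w(f)+O^*(\lambda),$$
which proves the claim.

Finally, put $x'(f)=w(f)$ on faces and $x'(p)=\min_{i\ge0}(\bar w(p_i)-i)$ on vertices. Then $x'$ increases by at least 1 toward each parent. By Claim 3, it differs from $\bar w$ by $O^*(\lambda)$. Claim 2 now gives condition 1 of Definition 6. ∎

### 7.3 Proof of Lemma 5

Let $z$ be a vertex of $S$ at distance $\gtrsim b^{m+1}$ from $H$. Choose a face of $P_m$ at $\pi_m(z)$, and an edge $e_0$ on it. Extend the rest of its boundary to a spanning tree, rooted on that boundary.

Give each vertex the negative of its depth, and give each face its depth in the dual tree. Since $P_m$ has $O^*(b^6)$ vertices, this is a $b^7$-drainage.

Apply Lemma 9 $m$ times. We obtain a $\lambda$-drainage $x$ of $S$ with $\lambda=b^7\kappa^{O(m)}$. The step from $P_k$ to $P_{k-1}$ moves the rim by $O^*(b^k)$ in $S$. So the final rim is within $O^*(b^m)$ of $z$, and it avoids $H$.

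Let $T$ be the barycentric subdivision of the closed side of the rim that contains $H$. Define $x_0$ as follows.

- At an original vertex $v$, put $x_0=4x(v)$.
- At the center of a face $F$, put $x_0=4(x(F)-\lambda-1)$.
- At the midpoint of a tree edge, take the average over its two ends.
- At the midpoint of a non-tree edge other than $e_0$, take the average over its two faces.
- At the midpoint $\mathbf s$ of $e_0$, take the value of its face in $T$, minus 2.

Let $\mathbf t$ be the root. The two halves of every tree edge are steep. So are the two halves of every dual tree edge in $T$, the edges at $\mathbf s$, and all edges from a face center to an original vertex.

Thus every vertex other than $\mathbf t$ has a steep edge going up, and every vertex other than $\mathbf s$ has one going down. The rim consists of two directed $\mathbf s$–$\mathbf t$ paths. All changes along edges are $O(\lambda)$. Hence $x_0$ is an $O(\lambda)$-height function. ∎

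## 8 The Second Coordinate

This section proves Lemma 6. Write $d$ for the metric of the ambient graph, so $d\le d_T$. We may assume $\kappa,\Lambda\le N$, since otherwise any injection into $\{1,\dots,N\}$ suffices. Call a quantity *small* if it is at most $(\kappa\Lambda\log N)^{O(1)}$.

### 8.1 A left-to-right order

The steep edges form a planar $st$-graph. Each of its inner faces is bounded by two directed paths. The faces can be ordered so that replacing left sides by right sides, one face at a time, produces directed $\mathbf s$–$\mathbf t$ paths $\sigma_0,\dots,\sigma_J$. These sweep $T$ from its left boundary to its right boundary [19].

The *index* $j(v)$ of a vertex is the first $j$ with $v\in\sigma_j$. We use two facts.

**(a)** If $uv$ is an edge of $T$ and $j(u)\le j\le j(v)$, then $\sigma_j$ contains $u$ or $v$. Otherwise the edge would cross $\sigma_j$.

**(b)** Every vertex of $\sigma_j$ lies on or is adjacent to $\sigma_{j-1}$.

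To prove (b), consider a new vertex $v$ on the right side of the swept face. This face has no vertex in its interior. The edges of $T$ inside it are not steep, so they do not join two vertices of the same side. If $v$ has such an edge, it leads to the left side. If it has none, the predecessor and successor of $v$ are joined by an edge. That edge is steep, so it is the left side.

### 8.2 Making nearby levels equally long

Let $L=\lceil\log_2N\rceil+1$, $\omega=\Lambda+1$ and $\eta=1/(100L^2)$. Let $\epsilon=1/(\kappa^{C''}L^2)$ for a large constant $C''$. For $0\le i\le L$, put $s_i=2^i\omega/(\epsilon\eta)$ and take an $s_i$-net $Z_i$ for $d$.

With independent standard Laplace variables $\xi_{i,z}$, define
$$x(v)=x_0(v)+\epsilon\sum_{i=0}^L\sum_{z\in Z_i}\xi_{i,z}\,\max\{0,\,2s_i-d(v,z)\}.$$

With high probability all $|\xi_{i,z}|$ are $O(L)$. Each edge meets the supports of $O^*(1)$ terms for each $i$. So the perturbation changes by at most 1 along an edge. Thus $x$ changes by at most $\omega$ along every edge, and increases by at least 1 at each step of every $\sigma_j$.

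A *window of rank $i$* is an interval $[a2^i\omega,(a+1)2^i\omega)$ with $a\in\mathbb Z$. For a window $I$ and an interval $\mathcal J$ of indices, let $n_I(\mathcal J)$ count the vertices with $x(v)\in I$ and $j(v)\in\mathcal J$.

**Lemma 10.** *There is a small $T_0$ such that, with high probability, all adjacent windows $I,I'$ of rank $i\le L$ and all $\mathcal J$ satisfy*
$$n_I(\mathcal J)\le e^{4\eta}\,n_{I'}(\mathcal J)+4^iT_0.$$

*Proof.* Condition on the variables of all other scales. For each $v$, some $\xi_{i,z}$ has coefficient at least $\epsilon s_i=2^i\omega/\eta$ in $x(v)$. Shifting a Laplace variable by at most $\eta$ changes its density by a factor of at most $e^\eta$. Hence
$$\Pr[x(v)\in I]\le e^\eta\Pr[x(v)\in I'].$$
The indices are not random, so the expected counts satisfy the same inequality.

Vertices at distance more than $4s_i$ depend on disjoint variables. By almost quadratic growth, the vertices split into $O^*(s_i^2L)$ classes, with independence inside each class. In each class, Chernoff's bound shows that a count deviates from its mean $M$ by at most $\eta M+O(L/\eta)$, except with probability $N^{-\Omega(1)}$. The exponent can be made arbitrarily large.

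Summing over the classes gives the inequality, since $s_i^2$ is $4^i$ times a small quantity. With high probability the values of $x$ lie in a fixed range of polynomial length. So a union bound over polynomially many choices of $I$ and $\mathcal J$ finishes the proof. ∎

Let $\nu_a$ be the counting measure $n_I$ of the $a$-th window of rank 0. Spread the mass of each index $j$, which is at most $\omega$, uniformly over $(j-1,j]$. Add Lebesgue measure outside $[-1,J]$.

For a window of rank $i$, the normalized count $n_I/2^i$ is the average of the normalized counts of its two halves. So Lemma 10 also compares a window with its parent. If $|a-a'|\le2^k$, their ancestors of rank $k$ are equal or adjacent. Chaining at most $2k+1$ comparisons gives, for $k\le L$ and every real interval $\mathcal J$,
$$\nu_a(\mathcal J)\le\Big(1+\frac1{4L}\Big)\nu_{a'}(\mathcal J)+2^kT_1,\tag{3}$$
where $T_1$ is small.

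### 8.3 Correcting arc length

Renumber the windows of rank 0 so that the occupied ones lie in $\{0,\dots,2^L\}$. We construct nondecreasing functions $Y_a$ whose derivatives with respect to $\nu_a$ lie in $[1/8,4]$, and such that consecutive functions are uniformly close.

Put $B_k=4L\,2^kT_1$. Suppose $|a-a'|\le2^k$ and $Y_{a'}$ is already defined. To *transfer* it to $a$, partition $\mathbb R$ into intervals of $\nu_a$-mass $B_k$. Keep the values of $Y_{a'}$ at their endpoints, and interpolate proportionally to $\nu_a$.

By (3), each interval has $\nu_{a'}$-mass $(1\pm1/L)B_k$. So a transfer changes the bounds on the derivative by factors $1\pm1/L$. As long as the derivative is at most 4, it changes the function by at most $8B_k$.

Let $Y_0$ be a primitive of $\nu_0$, and let $Y_{2^L}$ be its transfer. For $k=L-1,\dots,0$ and each odd multiple $a$ of $2^k$, let $Y_a$ be the average of the transfers of $Y_{a-2^k}$ and $Y_{a+2^k}$. There are $L+1$ rounds, so all derivatives stay in $[1/8,4]$.

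Let $\Delta_k$ be the largest uniform distance between the functions at consecutive multiples of $2^k$. Then
$$\Delta_L\le8B_L,\qquad\Delta_k\le\tfrac12\Delta_{k+1}+8B_k.$$
Hence $\Delta_0\le8(L+1)B_0$, which is small.

Let $a(v)$ be the window of rank 0 containing $x(v)$. Define
$$y(v)=Y_{a(v)}(j(v)),\qquad\phi(v)=(x(v),y(v)).$$

**Expansion.** Let $uv$ be an edge with $j(u)\le j(v)$. Since $|a(u)-a(v)|\le1$,
$$|y(u)-y(v)|\le\Delta_0+4\,\nu_{a(u)}\big((j(u),j(v)]\big).$$
By (a), each vertex counted on the right lies on a path $\sigma_j$ through $u$ or $v$. Its value of $x$ is within $2\omega$ of both $x(u)$ and $x(v)$. So it is within distance $2\omega$ of $u$ or $v$, and the number of such vertices is small. Thus $\phi$ has a small Lipschitz constant $D_1$.

**Contraction.** First let $p,q$ lie in the same window $a$, with $j(p)\le j(q)$. Let $V_j$ be the set of vertices of $\sigma_j$ in this window. It is nonempty and has $d_T$-diameter at most $\omega$.

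If the window has no vertex of index $j$, then $V_j\subseteq V_{j-1}$. In any case, (b) shows that every vertex of $V_j$ is within $3\omega$ of every vertex of $V_{j-1}$. Therefore
$$d_T(p,q)\le\omega+3\omega\,\nu_a\big((j(p),j(q)]\big)\le\omega+24\omega\,|y(p)-y(q)|.$$

For general $p,q$, follow $\sigma_{j(p)}$ from $p$ to a vertex $p'$ in the window of $q$. Then $d_T(p,p')\le|x(p)-x(q)|+\omega$ and $|y(p)-y(p')|\le D_1d_T(p,p')$. Applying the previous inequality to $p'$ and $q$ gives
$$d_T(p,q)\le D\,\big(\|\phi(p)-\phi(q)\|+1\big)$$
for a small $D$.

Only a bounded part of each $Y_a$ is needed, and it is piecewise linear with polynomially many pieces. Sampling the Laplace variables to $O(\log N)$ bits changes no window membership, with high probability. So the construction takes polynomial time, which completes the proof of Lemma 6. ∎
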